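\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{THEO}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{remarks}[prop]{Remarks}

\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\EE{{\mathbb E}}
\def\cE{{\mathcal E}}
\def\cH{{\mathcal H}}
\def\cI{{\mathcal I}}
\def\cJ{{\mathcal J}}
\def\eps{\varepsilon}
\def\ph{\varphi}

\begin{document}

\title{Counting the zeros of fractional eigenfunctions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Sturm's oscillation theorem for the fractional Laplacian $(-\Delta)^s$, $s\in(0,2)$, on an interval and on the radial functions of a ball: the $k$-th eigenfunction has exactly $k-1$ zeros. The proof uses an identity related to the multiplicative factorization by which Patie and Simon intertwined Riemann-Liouville derivatives. It extends to complete Bernstein functions of the Laplacian, and it also shows that for $s\in(0,1)$ the ground state of every bounded open set is superharmonic.
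\end{abstract}

\maketitle

\section{Introduction and statement of the result}

Let $s>0$, let $\Omega\subset\RR^d$ be a bounded open set, and let $\cH^s(\Omega)$ be the closure of $C_c^\infty(\Omega)$ in $H^s(\RR^d)$. The fractional Laplacian $(-\Delta)^s$ on $\Omega$, with zero exterior condition, is the self-adjoint operator in $L^2(\Omega)$ given by the form
$$\cE_s(u)\;=\;\int_{\RR^d}|\xi|^{2s}\,|\hat u(\xi)|^2\,d\xi,\qquad u\in\cH^s(\Omega),$$
where the Fourier transform is unitary. Its spectrum is discrete and positive. Eigenfunctions will be taken real, and equal to zero outside $\Omega$.

When $\Omega$ is the unit ball $B$, denote by $\lambda_{d,1}\le\lambda_{d,2}\le\cdots$ the eigenvalues on radial functions, counted with multiplicity, and by $f_{d,k}(|x|)$ corresponding orthonormal eigenfunctions. These describe the whole spectrum. Indeed, by Bochner's formula for the Fourier transform, the products
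\begin{equation}\label{prod}
Y(x)\,f_{d+2\ell,k}(|x|),
\end{equation}
with $Y$ a homogeneous harmonic polynomial of degree $\ell$, are eigenfunctions with eigenvalue $\lambda_{d+2\ell,k}$ and span $L^2(B)$; see Theorem IV.3.10 in \cite{SW}, and \cite{DKK}. On the interval $(-1,1)$, the even eigenfunctions are the $f_{1,k}(|x|)$ and the odd ones are the $xf_{3,k}(|x|)$.

Introduce finally the normalized Bessel functions
$$\cJ_d(r)\;=\;\sum_{n\ge0}\frac{(-r^2/4)^n}{n!\,(d/2)_n}\qquad\mbox{and}\qquad\cI_d(r)\;=\;\sum_{n\ge0}\frac{(r^2/4)^n}{n!\,(d/2)_n},$$
which are the smooth radial solutions of $\Delta u=-u$ and $\Delta u=u$ with $u(0)=1$. Write $\zeta_{d,1}<\zeta_{d,2}<\cdots$ for the positive zeros of $\cJ_d$, and put $\zeta_{d,0}=0$.

\begin{THEO}
Let $s\in(0,2)$.

{\rm (a)} For every $n\ge1$, the $n$-th eigenfunction of $(-\Delta)^s$ on $(-1,1)$ has exactly $n-1$ zeros in $(-1,1)$, and they are simple.

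{\rm (b)} For all $d,k\ge1$, the function $f_{d,k}$ has exactly $k-1$ zeros $\rho_1<\cdots<\rho_{k-1}$ in $[0,1)$. They are simple, and with $\mu=\lambda_{d,k}^{1/(2s)}$ one has
$$\zeta_{d+2,j-1}\;<\;\mu\rho_j\;<\;\zeta_{d+2,j},\qquad 1\le j\le k-1.$$
\end{THEO}

For $s=1$ this is classical. For the non-local operator, the usual proofs of the theorems of Sturm and Courant break down. There is no Cauchy problem at an interior point, and the restrictions of an eigenfunction to its nodal domains are not orthogonal for $\cE_s$. The question was studied by Ba\~nuelos and Kulczycki \cite{BK}, and we refer to Frank's survey \cite{F} for its context. The standard tool is the extension to a half-space, which on the interval allows $2n-2$ changes of sign; see \cite{BK} for $s=1/2$, and also \cite{FL}. The sharp count for the \emph{second} radial eigenfunction, with $s<1$ and a non-decreasing radial potential, is due to Frank, Lenzmann and Silvestre \cite{FLS} in $\RR^d$ and to Fall and Weth \cite{FW} in the ball. On the interval, the eigenvalues are known to be simple for $s<1$ \cite{KKMS,K2,FGMP}, and the eigenfunctions of large index were approximated in \cite{K2}. As far as we know, the sharp count for all indices had not been obtained for any non-integer $s$, even on the interval.

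An identity in our proof has a counterpart in the paper \cite{PS}. There Patie and Simon intertwine left-sided and right-sided Riemann-Liouville derivatives of order $s\in(1,2)$ by the multiplicative kernel of a random variable $V_s$ with density
$$v_s(t)\;=\;\frac{(-\sin\pi s)\,t^{s-2}(1+t)}{\pi(t^{2s}-2t^s\cos\pi s+1)},\qquad t>0.$$
Their key argument, first proved in \cite{S}, is that the supremum of the spectrally positive $s$-stable process is distributed as $V_s$ times the supremum of the spectrally negative one. At an independent exponential time, the Wiener-Hopf formul\ae\ of Chapter VII in \cite{B} turn this identity in law into
\begin{equation}\label{key}
\EE\left[\frac1{1+zV_s}\right]\;=\;\frac{z-1}{z^s-1}\cdot
\end{equation}
This is equivalent to the case $s>1$ of our Lemma \ref{frac}, in which we replace $z$ by $A=-\Delta/\mu^2$. Then \eqref{key} says that the Markov kernel $\EE[(1+V_sA)^{-1}]$ carries the non-local operator $A^s-1$ to the local operator $A-1$, and a compensated form of this relation holds for $s<1$. We deduce that every radial eigenfunction with eigenvalue $\mu^{2s}$ can be written, up to its sign, as
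\begin{equation}\label{mix}
a\,\cJ_d(\mu r)\;-\;\int_0^\infty\cI_d(\mu\sqrt t\,r)\,m(dt)
\end{equation}
with a \emph{positive} measure $m$. It then remains to count the intersections of a Bessel function with a positive increasing one.

In Section 3 we extend the theorem to all unbounded complete Bernstein functions of the Laplacian. We also apply the same method to the ground state $\ph\ge0$ of an arbitrary bounded open set $\Omega$, with eigenvalue $\lambda$, and obtain
$$-\Delta\ph\;\ge\;\lambda^{1/s}\ph\quad\mbox{in $\Omega$, for every $s\in(0,1)$.}$$
In particular the ground state of an interval is concave, as conjectured by Ba\~nuelos, Kulczycki and M\'endez-Hern\'andez \cite{BKM}. Superharmonicity had been proved for $s=1/2$ in \cite{BK}. For $1/s$ an integer, it is due to Ka{\ss}mann and Silvestre in the ball and to Ba\~nuelos and DeBlassie in Lipschitz domains; see \cite{BD}. A computer-assisted proof for $s\in(1/2,1)$ and balls of dimension at most $11$ is given in \cite{AJ}.

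Two of our ingredients have close relatives elsewhere. On the half-line, the generalized eigenfunctions are known to be a sine minus a completely monotone function. This was found in \cite{KKMS} for $s=1/2$ and by Kwa\'snicki \cite{K1} for complete Bernstein functions, and the quotient in \eqref{key}, in the general form of our Lemma \ref{Pick}, is central in \cite{K1}. Formula \eqref{mix} is an exact counterpart in a bounded domain, although $m$ is no longer explicit. Similar decompositions are used for asymptotic purposes in \cite{CK}. Second, the positivity of $m$ comes from the monotonicity of the symbol, through a computation in the spirit of Trench's work on Toeplitz matrices \cite{T}.

\section{Proof of the theorem}

Recall that $\cJ_d'(r)=-(r/d)\cJ_{d+2}(r)$ and that
\begin{equation}\label{inter}
\zeta_{d,k}\;<\;\zeta_{d+2,k}\;<\;\zeta_{d,k+1},\qquad k\ge1.
\end{equation}
The $k$-th radial eigenvalue of $-\Delta$ on $B$ is $\zeta_{d,k}^2$ for the Dirichlet condition and $\zeta_{d+2,k-1}^2$ for the Neumann condition. For $s=1$ the function $f_{d,k}$ is a multiple of $\cJ_d(\zeta_{d,k}\,\cdot)$ and the theorem is clear, so we suppose $s\ne1$.

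We first locate $\mu_{d,k}=\lambda_{d,k}^{1/(2s)}$ among the Bessel zeros. The comparisons with the Dirichlet and Neumann Laplacians are known, see \cite{CS} and \cite{N}, and we include their short proofs.

\begin{prop}\label{loc}
One has
$$\zeta_{d+2,k-1}\le\mu_{d,k}<\zeta_{d,k}\quad\mbox{if $s<1$},\qquad\quad\zeta_{d,k}<\mu_{d,k}<\zeta_{d+2,k}\quad\mbox{if $1<s<2$}.$$
Moreover, $\mu_{1,k}<\mu_{3,k}<\mu_{1,k+1}$ in both cases.
\end{prop}

\begin{proof}
If $0<s<s'\le2$ and $u\in\cH^{s'}(B)$ has unit $L^2$-norm, then $\cE_s(u)^{1/s}<\cE_{s'}(u)^{1/s'}$ by Jensen's inequality. Apply this on the span of the first $k$ radial eigenfunctions for $s'$. The min-max principle shows that $\mu_{d,k}$ is strictly increasing in $s\in(0,2]$. Its value at $s=1$ is $\zeta_{d,k}$.

To bound its value at $s=2$, let
$$u_i(x)\;=\;\big(\cJ_d(\zeta_{d+2,i}|x|)-\cJ_d(\zeta_{d+2,i})\big){\bf 1}_B(x),\qquad 1\le i\le k.$$
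These functions vanish on $\partial B$ together with their gradients, so they belong to $\cH^2(B)$. In $B$ they differ by constants from Neumann eigenfunctions. Hence their gradients are orthogonal, their Laplacians are orthogonal, and on their span
$$\|\Delta u\|^2\;\le\;\zeta_{d+2,k}^2\|\nabla u\|^2\;\le\;\zeta_{d+2,k}^2\|u\|\,\|\Delta u\|.$$
This gives $\mu_{d,k}\le\zeta_{d+2,k}$ at $s=2$.

Suppose now $s<1$, and let $L\ge0$ be the Neumann Laplacian of $B$. For $t>0$ and real $u\in\cH^s(B)$,
$$\langle u,(t-\Delta)^{-1}u\rangle\;=\;\sup_{v\in H^1(\RR^d)}\big\{2\langle u,v\rangle-\|\nabla v\|^2-t\|v\|^2\big\}\;\le\;\langle u,(t+L)^{-1}u\rangle,$$
because restricting the integrals to $B$ increases the expression in braces. Since
$$z^s\;=\;\frac{\sin\pi s}\pi\int_0^\infty\Big(1-\frac t{z+t}\Big)t^{s-1}dt,$$
we get $\cE_s(u)\ge\|L^{s/2}u\|^2$. The min-max principle on radial functions yields $\mu_{d,k}\ge\zeta_{d+2,k-1}$. On the odd functions of $(-1,1)$, it yields $\mu_{3,k}\ge(k-\frac12)\pi$.

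For the last claim, note that $\zeta_{1,k}=(k-\frac12)\pi$ and $\zeta_{3,k}=k\pi$, and that $\zeta_{5,k}$, the $k$-th positive root of $\tan r=r$, is less than $(k+\frac12)\pi$. Thus
$$\mu_{1,k}<(k-\tfrac12)\pi\le\mu_{3,k}<k\pi\le\mu_{1,k+1}$$
if $s<1$, whereas $\mu_{1,k}<k\pi<\mu_{3,k}<(k+\frac12)\pi<\mu_{1,k+1}$ if $s>1$.
\end{proof}

Next, we prove an identity which is valid on both sides of $s=1$. Put $\eps=1$ if $s<1$ and $\eps=-1$ if $s>1$, and
$$\kappa(dt)\;=\;\frac{|\sin\pi s|\,t^s}{\pi(t^{2s}-2t^s\cos\pi s+1)}\,dt,\qquad t>0.$$
Observe that $\int t^{-1}\kappa(dt)<\infty$.

\begin{lemma}\label{frac}
For $z>0$, $z\ne1$, one has
\begin{equation}\label{PF}
\frac1{z^s-1}\;=\;\frac1{s(z-1)}\;+\;\eps\int_0^\infty\frac{\kappa(dt)}{z+t}\cdot
\end{equation}
\end{lemma}

\begin{proof}
Since $s<2$, the only root of $z^s=1$ with $|\arg z|\le\pi$ is $z=1$. The function $R(z)=(z^s-1)^{-1}-(s(z-1))^{-1}$ is therefore holomorphic in $\CC\setminus(-\infty,0]$ and continuous up to each side of the cut. It is bounded near $0$ and tends to $0$ uniformly at infinity. Cauchy's formula on a keyhole contour gives
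$$R(z)\;=\;-\frac1\pi\int_0^\infty\frac{{\rm Im}\,R(-t+{\rm i}0)}{z+t}\,dt,$$
and ${\rm Im}\,R(-t+{\rm i}0)=-t^s\sin(\pi s)/|t^se^{{\rm i}\pi s}-1|^2$.
\end{proof}

When $s>1$, letting $z\to\infty$ shows that $\kappa$ has mass $1/s$, and $(1+t)t^{-1}\kappa(dt)$ is the law of $1/V_s$. In this case \eqref{PF}, multiplied by $z-1$, is exactly \eqref{key}.

Let now $\ph$ be an eigenfunction on a bounded open set $\Omega$, with eigenvalue $\mu^{2s}$, $\mu>0$. Let $A=-\Delta/\mu^2$ act on the whole of $\RR^d$, and write $z=|\xi|^2/\mu^2$ for its symbol. Define
$$\nu\;=\;(A^s-1)\ph\qquad\mbox{and}\qquad w_t\;=\;(t+A)^{-1}\nu,\quad t>0.$$
The eigenvalue equation says that the distribution $\nu\in H^{-s}(\RR^d)$ vanishes in $\Omega$. Consequently $w_t\in H^{2-s}(\RR^d)\subset L^2(\RR^d)$ satisfies
\begin{equation}\label{wt}
(t+A)w_t\;=\;0\quad\mbox{in }\Omega.
\end{equation}
Testing the eigenvalue equation against $\ph$ gives also
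\begin{equation}\label{energy}
\int_{\RR^d}(z^s-1)\,|\hat\ph|^2\,d\xi\;=\;0.
\end{equation}

\begin{prop}\label{Helm}
The integral $W=\int_0^\infty w_t\,\kappa(dt)$ converges absolutely when tested against a Schwartz function. It defines a tempered distribution, and
$$(A-1)(\ph-\eps W)\;=\;0\quad\mbox{in }\Omega.$$
\end{prop}

\begin{proof}
For a Schwartz function $\eta$ one has
$$\int_0^\infty\!\!\int_{\RR^d}\frac{|z^s-1|}{z+t}\,|\hat\ph\,\hat\eta|\,d\xi\,\kappa(dt)\;\le\;\|\ph\|\,\|(A^s-1)\eta\|\int_0^\infty\frac{\kappa(dt)}t\;<\;\infty.$$
By Fubini's theorem, $W$ is the tempered distribution with Fourier transform $(z^s-1)\hat\ph\int(z+t)^{-1}\kappa(dt)$. Multiplying \eqref{PF} by $(z-1)(z^s-1)\hat\ph$ shows that $(A-1)(\ph-\eps W)=\nu/s$ on $\RR^d$, and $\nu$ vanishes in $\Omega$.
\end{proof}

The next proposition is the main step. It shows that in the radial case all the $w_t$ have the same sign in $B$, however much $\ph$ oscillates.

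\begin{prop}\label{dec}
Suppose that $\Omega=B$ and $\ph(x)=f(|x|)$. After changing $\ph$ into $-\ph$ if necessary, one has
\begin{equation}\label{Phi}
\Phi(t)\;:=\;\int_B\ph(x)\,\cI_d(\mu\sqrt t\,|x|)\,dx\;>\;0\qquad\mbox{for all }t>0,
\end{equation}
and there is $a\in\RR$ such that
\begin{equation}\label{Fg}
\eps f(r)\;=\;a\,\cJ_d(\mu r)\;-\;g(r),\qquad0\le r<1,
\end{equation}
where $g(r)=\sum_{n\ge0}g_nr^{2n}$ converges on $[0,1)$ and $g_n>0$ for every $n$.
\end{prop}

\begin{proof}
The function $w_t$ is real and radial, and it is smooth in $B$ by \eqref{wt} and elliptic regularity. Hence
$$w_t(x)\;=\;-c(t)\,\cI_d(\mu\sqrt t\,|x|),\qquad x\in B,$$
for some $c(t)\in\RR$. Since $\ph$ vanishes outside $B$, Plancherel's formula gives
$$c(t)\Phi(t)\;=\;-\int_{\RR^d}w_t\,\ph\,dx\;=\;-\int_{\RR^d}\frac{z^s-1}{z+t}\,|\hat\ph|^2\,d\xi.$$
Adding \eqref{energy} divided by $1+t$, we obtain
\begin{equation}\label{sign}
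c(t)\Phi(t)\;=\;\frac1{1+t}\int_{\RR^d}\frac{(z^s-1)(z-1)}{z+t}\,|\hat\ph|^2\,d\xi.
\end{equation}
The right-hand side is positive, because $(z^s-1)(z-1)>0$ for $z\ne1$. So the continuous function $\Phi$ has no zero on $(0,\infty)$, and we may assume \eqref{Phi}. By \eqref{sign}, the function $c$ is then positive and continuous. Set
$$g(r)\;=\;\int_0^\infty\cI_d(\mu\sqrt t\,r)\,c(t)\,\kappa(dt)\;\in\;(0,\infty].$$
By Proposition \ref{Helm} and Tonelli's theorem, $\int g(|x|)\eta(x)\,dx$ is finite for all non-negative $\eta\in C_c^\infty(B)$. As $g$ is non-decreasing, it is finite on $[0,1)$, and $W=-g(|\cdot|)$ in $B$. Expanding $\cI_d$ gives the power series of $g$, with positive coefficients. Finally, $\ph-\eps W$ is a radial solution of $(\Delta+\mu^2)u=0$ in $B$ by Proposition \ref{Helm}. It is therefore a multiple of $\cJ_d(\mu|x|)$, which proves \eqref{Fg}.
\end{proof}

In particular $\ph$ has a real-analytic representative in $B$, and this is the one whose zeros we count.

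\medskip

\noindent
{\bf End of the proof.} Let $f=f_{d,k}$ and $\mu=\mu_{d,k}$, with the sign of $f$ chosen as in Proposition \ref{dec}. Write
$$F(r)\;=\;a\,\cJ_d(\mu r)\qquad\mbox{and}\qquad u\;=\;\eps f\;=\;F-g.$$
We will use three facts.

\smallskip

(i) One has $u<0$ wherever $F\le0$, since $g>0$.

\smallskip

(ii) Let $J\subset(0,1)$ be an open interval on which $F>0$, and let $q=u/F$. The coefficients of $g$ are positive, so that $h=g''+\frac{d-1}rg'+\mu^2g>0$, and on $J$
$$\big(r^{d-1}F^2q'\big)'\;=\;\big(r^{d-1}(u'F-uF')\big)'\;=\;-r^{d-1}hF\;<\;0.$$
Hence $q'$ vanishes at most once in $J$, and if it does, it is positive before this point and negative after it. If the left end of $J$ is $0$, then $q'<0$ on $J$, because $u'(0)=F'(0)=0$.

\smallskip

(iii) If $\sigma\in[0,1)$ and $F'(\sigma)=0$, then $|F(\sigma)|\ge|F(1)|$. Indeed, the derivative of $F'^2+\mu^2F^2$ is $-2(d-1)F'^2/r\le0$.

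\smallskip

We begin with the behaviour at $r=1$. By (i) and (ii), $f$ has finitely many zeros in $[0,1)$, so it has a constant sign on some interval $(r',1)$. For $r'<r''<1$ one has $\cI_d(\tau r')/\cI_d(\tau r'')\to0$ as $\tau\to\infty$. Thus for large $t$ the contribution of $\{|x|>r''\}$ to $\Phi(t)$ dominates that of $\{|x|\le r'\}$, and \eqref{Phi} forces
\begin{equation}\label{near}
f\;>\;0\quad\mbox{on }(r',1).
\end{equation}
If $s<1$, this means that $F>g$ near $1$. If $s>1$, then $\ph$ is a radial function in $H_0^1(B)$, so that $u(r)\to0$ as $r\to1$. In both cases $F(1)\ge g(1-)$, and since $g$ is strictly increasing,
$$F(1)\;>\;g(r)\;>\;0\qquad\mbox{for all }r\in[0,1).$$
In particular $a\ne0$. Together with (i) and (iii), this shows that
\begin{equation}\label{crit}
u(\sigma)F(\sigma)\;>\;0\quad\mbox{at every critical point $\sigma\in[0,1)$ of $F$.}
\end{equation}

Let $r_1<\cdots<r_N$ be the zeros of $F$ in $(0,1)$. By Proposition \ref{loc} and \eqref{inter},
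$$N=k-1\quad\mbox{if }s<1,\qquad\quad N=k\quad\mbox{if }s>1.$$
Put $r_0=0$, $r_{N+1}=1$ and $J_i=(r_i,r_{i+1})$. As $F(1)>0$, the function $F$ is positive on $J_i$ exactly when $N-i$ is even. We have $u(0)\ne0$ by \eqref{crit}, so by (i) all the zeros of $u$ lie in these intervals. Recall also that $u(r_i)<0$ for $1\le i\le N$.

Suppose first that $i<N$ and that $N-i$ is even. If $i>0$, then $J_i$ contains a critical point of $F$, where $u>0$ by \eqref{crit}. By (ii), $q$ increases from $-\infty$ to a positive maximum and then decreases to $-\infty$, and $q'$ vanishes only at the maximum. So $u$ has exactly two zeros in $J_i$, both simple. If $i=0$, then $u(0)>0$ and $q'<0$, so $u$ has exactly one zero in $J_0$, which is simple. For either parity of $N\ge1$, we find $N-1$ zeros in $[0,r_N]$.

It remains to examine $J_N$. If $s<1$ and $N=0$, then $q$ is decreasing and positive near $1$, so there is no zero. If $s<1$ and $N\ge1$, then $q$ starts from $-\infty$ and is positive near $1$. By (ii), it is positive at every point where $q'\le0$, so it has exactly one zero, which is simple. If $s>1$, then $q$ is negative near $1$ by \eqref{near} and tends to $0$, so it cannot be decreasing near $1$. By (ii), it is increasing on the whole of $J_N$, and there is no zero. In every case, $f$ has exactly $k-1$ zeros in $[0,1)$, all simple.

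To locate them, consider the consecutive critical points $\sigma_j=\zeta_{d+2,j}/\mu$ of $F$, for $0\le j\le k-1$. They lie in $[0,1]$ by Proposition \ref{loc}, and the $F(\sigma_j)$ alternate in sign. If $\sigma_j<1$, then \eqref{crit} applies. The equality $\sigma_{k-1}=1$ requires $s<1$, and then $u$ and $F$ are both positive near $1$. Hence each of the $k-1$ intervals $(\sigma_{j-1},\sigma_j)$ contains a zero of $u$. This completes the proof of (b).

By the last claim of Proposition \ref{loc}, the eigenvalues of the interval are simple and their parities alternate. The $n$-th eigenfunction is thus a multiple of $f_{1,k}(|x|)$ if $n=2k-1$, and of $xf_{3,k}(|x|)$ if $n=2k$. By (b), these have respectively $2k-2$ and $2k-1$ zeros, all simple. This proves (a).
\qed

\begin{remarks}
(a) The nodal set of the eigenfunction \eqref{prod} is the union of the cone $\{Y=0\}$ and of exactly $k-1$ concentric spheres. Its number of nodal domains is therefore the same for all $s\in(0,2)$.

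(b) The proof says nothing about Courant's theorem in general domains, or about sums of functions \eqref{prod} of different degrees which share an eigenvalue. It does not cover $s>2$ either, because the non-real roots of $z^s=1$ then add oscillating terms to \eqref{Fg}.
\end{remarks}

Formula \eqref{sign} also gives information on the Fourier side.

\begin{prop}
Let $s\in(0,2)$ and let $\ph$ be a radial eigenfunction on $B$. Then the entire function $y\mapsto\hat\ph(y,0,\ldots,0)$ has only real zeros.
\end{prop}

\begin{proof}
Up to a constant factor, this function is $\Phi(-y^2/\mu^2)$, where $\Phi$ is the entire function of $t$ defined by the integral in \eqref{Phi}. The derivation of \eqref{sign} is valid for all $s\in(0,2)$ and all $t\in\CC\setminus(-\infty,0]$, with $c(t)$ complex. The integral in \eqref{sign} is positive for $t>0$, and its imaginary part is non-zero for $t\notin\RR$. Hence $\Phi$ can vanish only on $(-\infty,0]$.
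\end{proof}

\section{Further results with complete Bernstein functions}

In this section we replace $z^s$, $s<1$, by a complete Bernstein function
\begin{equation}\label{CBF}
\psi(z)\;=\;bz\;+\;\int_{(0,\infty)}\frac z{z+t}\,\Pi(dt),
\end{equation}
where $b\ge0$ and $\Pi$ is a positive measure integrating $(1+t)^{-1}$; see \cite{SSV}. An additive constant would only shift the spectrum. We assume that $\psi$ is unbounded, and that $\Pi\ne0$ in order to exclude the classical case. Examples are $z^s$ and $z+z^s$ for $s<1$, the relativistic symbol $\sqrt{z+M^2}-M$, and $\log(1+z)$.

The operator $\psi(-\Delta)$ on a bounded open set $\Omega$ is defined by closing the form $\int\psi(|\xi|^2)|\hat u|^2d\xi$ from $C_c^\infty(\Omega)$. Its spectrum is discrete because $\psi(z)\to\infty$. Since $\psi$ is an increasing bijection of $(0,\infty)$, each eigenvalue can be written $\psi(\mu^2)$ with a unique $\mu>0$, and we set
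$$\Psi(z)\;=\;\psi(\mu^2z)/\psi(\mu^2).$$

\subsection{Extending the oscillation theorem}
The following substitute for Lemma \ref{frac} is a standard consequence of Nevanlinna's representation; compare \cite{K1}.

\begin{lemma}\label{Pick}
There is a non-zero positive measure $\kappa$ on $(0,\infty)$ with $\int t^{-1}\kappa(dt)<\infty$ such that
$$\frac1{\Psi(z)-1}\;=\;\frac1{\Psi'(1)(z-1)}\;+\;\int_{(0,\infty)}\frac{\kappa(dt)}{z+t},\qquad z>0,\ z\ne1.$$
\end{lemma}

\begin{proof}
By \eqref{CBF}, $\Psi$ maps the upper half-plane into itself, and so does $1/(1-\Psi)$. The latter function is real and analytic on $(0,\infty)$ except for a simple pole at $1$. Its Nevanlinna measure is therefore carried by $(-\infty,0]\cup\{1\}$, with mass $1/\Psi'(1)$ at $1$. This means that
$$\frac1{\Psi(z)-1}-\frac1{\Psi'(1)(z-1)}\;=\;\alpha-\beta z+\int_{[0,\infty)}\Big(\frac1{z+t}-\frac1{1+t}\Big)\kappa(dt)$$
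with $\alpha\in\RR$, $\beta\ge0$ and $\kappa\ge0$. The left-hand side tends to $0$ as $z\to+\infty$, so monotone convergence gives $\beta=0$ and $\int(1+t)^{-1}\kappa(dt)=\alpha$. It has a finite limit as $z\to0$, so $\kappa\{0\}=0$ and $\int t^{-1}\kappa(dt)<\infty$. Last, $\kappa=0$ would make $\Psi$ affine, which is excluded.
\end{proof}

Given an eigenfunction $\ph$ on $\Omega$, put $\nu=(\Psi(A)-1)\ph$ and $w_t=(t+A)^{-1}\nu$. Then $w_t\in L^2(\RR^d)$, because $\Psi(z)\le\max(1,z)$ by concavity. The relations \eqref{wt} and \eqref{energy} hold with $\Psi(z)$ in place of $z^s$. With Lemma \ref{Pick} in place of Lemma \ref{frac}, the proof of Proposition \ref{Helm} gives
\begin{equation}\label{Helm2}
(A-1)\Big(\ph-\int w_t\,\kappa(dt)\Big)\;=\;\frac\nu{\Psi'(1)}\;=\;0\quad\mbox{in }\Omega.
\end{equation}

\begin{prop}
Both parts of the theorem hold for $\psi(-\Delta)$, with $\mu$ defined by $\psi(\mu^2)=\lambda_{d,k}$.
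\end{prop}

\begin{proof}
We first check the bounds of Proposition \ref{loc} for the case $s<1$. As $\psi$ is strictly concave, Jensen's inequality gives $\int\psi(|\xi|^2)|\hat u|^2d\xi<\psi(\|\nabla u\|^2)$ for $u\in H^1_0(B)$ of unit norm, whence $\mu_{d,k}<\zeta_{d,k}$. Next, integrate the resolvent inequality from the proof of Proposition \ref{loc} according to \eqref{CBF}. If $b>0$, the form domain is $H_0^1(B)$, on which $\|\nabla u\|=\|L^{1/2}u\|$. We obtain
$$\int\psi(|\xi|^2)|\hat u|^2d\xi\;\ge\;\|\psi(L)^{1/2}u\|^2.$$
Since Bochner's formula applies to every radial symbol, it follows as before that $\mu_{d,k}\ge\zeta_{d+2,k-1}$ and $\mu_{1,k}<\mu_{3,k}<\mu_{1,k+1}$.

In \eqref{sign} the numerator becomes $(\Psi(z)-1)(z-1)$, which is again positive for $z\ne1$. By \eqref{Helm2}, Proposition \ref{dec} therefore holds with $\eps=1$. For $s<1$, the end of the proof of the theorem used only the conclusions of Propositions \ref{loc} and \ref{dec}, so it applies unchanged.
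\end{proof}

\subsection{Superharmonicity of ground states}
So far, radial symmetry has served to find the sign of $w_t$. For a non-negative eigenfunction, this sign can be found in any domain.

\begin{prop}
Let $\Omega\subset\RR^d$ be a bounded open set, and let $\ph\ge0$ be an eigenfunction of $\psi(-\Delta)$ on $\Omega$ with eigenvalue $\lambda=\psi(\mu^2)$. There is a constant $C>0$ such that
$$-\Delta\ph\;\ge\;\mu^2\ph+C\quad\mbox{in }\Omega$$
in the sense of distributions. In particular $\ph$ is superharmonic in $\Omega$, and it is strictly concave if $\Omega$ is an interval.
\end{prop}

\begin{proof}
Let $P_\tau=e^{-\tau\psi(-\Delta)}$ be the semigroup of the subordinate Brownian motion in $\RR^d$. The semigroup of the operator on $\Omega$ is that of this process killed on leaving $\Omega$, see Section 4.4 in \cite{FOT}, so it is dominated by $P_\tau$ on non-negative functions. Hence $P_\tau\ph\ge e^{-\lambda\tau}\ph$ almost everywhere on $\RR^d$. Testing against a non-negative function in $C_c^\infty(\RR^d)$ and differentiating at $\tau=0$ shows that $\nu\le0$ on $\RR^d$. So $\omega=-\nu$ is a positive tempered measure. It is non-zero, because $\hat\nu=(\Psi(z)-1)\hat\ph$.

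The convolution kernel $G_t(|x|)$ of $(t+A)^{-1}$ is a mixture of Gaussian densities, so it is positive and decreasing in $|x|$. Choose a ball $D\supset\Omega$ with $\omega(D)>0$, and let $\delta$ be its diameter. Then
$$-w_t\;=\;G_t(|\cdot|)*\omega\;\ge\;\omega(D)\,G_t(\delta)\quad\mbox{in }\Omega.$$
By \eqref{wt}, one has $(A-1)w_t=-(1+t)w_t$ in $\Omega$. Thus for every non-negative $\eta\in C_c^\infty(\Omega)$, \eqref{Helm2} gives
\begin{align*}
\langle(A-1)\ph,\eta\rangle\;&=\;\int(1+t)\,\langle-w_t,\eta\rangle\,\kappa(dt)\\
&\ge\;\omega(D)\int(1+t)\,G_t(\delta)\,\kappa(dt)\int_\Omega\eta\,dx.
\end{align*}
The constant in front of $\int_\Omega\eta\,dx$ is positive since $\kappa\ne0$, and finite since the left-hand side is. Multiplying by $\mu^2$ finishes the proof.
\end{proof}

\end{document}
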